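\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf 1}
\def\R{\mathbb R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\numberwithin{equation}{section}

\begin{document}

\title[One Sided Singular Integrals in All Dimensions]{Weighted Estimates for One Sided Singular Integrals in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a Calder\'on--Zygmund operator on $\R^n$ whose Dini kernel $K(x,y)$ vanishes for $y_n<x_n$. We prove the one sided $A_2$ theorem
\[
\|T\|_{L^2(w)\to L^2(w)}\lesssim [w]_{A_2^+}
\]
in every dimension. For $n\ge2$ even boundedness was open. The bound follows from two weight $A_p$--$A_\infty$ estimates, of strong and weak type, for maximal truncations. These also hold for one sided martingale transforms, and have a version for kernels supported in a cone. If the kernel may jump across the hyperplane $y_n=x_n$, the theorem is false for $n\geq2$, even qualitatively.
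\end{abstract}

\maketitle

\section{One-sided singular integrals}

This paper extends the sharp one sided weighted theory of singular integrals from the line to $\R^n$. A weight is a non-negative, locally integrable function that is not a.e.\ zero. Write $x=(x',x_n)$, and let $Q^-$ and $Q^+$ be the lower and upper halves of a cube $Q$ in the variable $x_n$. For two weights and $1<p<\infty$, set
\begin{equation}\label{e:Ap}
[w,\sigma]_{A_p^+}=\sup_Q\,\la w\ra_{Q^-}\la\sigma\ra_{Q^+}^{p-1},
\qquad \la f\ra_E=\frac1{|E|}\int_Ef\,dx .
\end{equation}
In the \emph{one weight case} $\sigma=w^{1-p'}$, we write $[w]_{A_p^+}$. With $M$ the Hardy--Littlewood maximal function, we use the weak $A_\infty$ constant of \cite{AHT},
\[
[w]_\infty=\sup_Q\frac1{w(3Q)}\int_QM(w\one_Q)\,dx .
\]
On the line it is at most a constant times the one sided characteristic
\[
[w]_{A_\infty^+}=\sup_I\frac1{w(I)}\int_IM_-(w\one_I)\,dx,\qquad M_-f=\sup_I\one_{I^+}\la|f|\ra_{I^-},
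\]
and likewise for the mirror image $[w]_{A_\infty^-}$. See Lemma~\ref{l:Ainfty}.

A \emph{Calder\'on--Zygmund operator} is an $L^2$ bounded operator $T$, given off the support of its argument by a kernel with $|K(x,y)|\lesssim|x-y|^{-n}$ and
\begin{equation}\label{e:smooth}
|K(x,y)-K(z,y)|+|K(y,x)-K(y,z)|\le\omega\Bigl(\frac{|x-z|}{|x-y|}\Bigr)\frac1{|x-y|^{n}}
\end{equation}
for $|x-z|\le\frac12|x-y|$. Here $\omega$ is increasing, subadditive, positive on $(0,1]$, and satisfies the Dini condition $\int_0^1\omega(t)\,dt/t<\infty$. The operator is \emph{one sided} if $K(x,y)=0$ for $y_n<x_n$. A \emph{one sided martingale transform} is an operator $Tf=\sum_{\text{dyadic }I}\varepsilon_I\la f,h_{I^+}\ra h_{I^-}$ on the line, with $|\varepsilon_I|\le1$ and $h_J$ the Haar function of $J$. The maximal truncations are, respectively,
\[
T_\sharp f(x)=\sup_{\delta>0}\Bigl|\int_{|x-y|>\delta}K(x,y)f(y)\,dy\Bigr|,\qquad
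T_\sharp f=\sup_{\delta>0}\Bigl|\sum_{|I|>\delta}\varepsilon_I\la f,h_{I^+}\ra h_{I^-}\Bigr| .
\]
The following is known on the line.

\begin{theorem}\label{t:known}
Let $n=1$, $1<p<\infty$ and $\sigma=w^{1-p'}$. Consider the inequalities
\begin{align}
\|T_\sharp\|_{L^p(w)\to L^{p,\infty}(w)}&\lesssim[w]_{A_p^+}^{1/p}[w]_{A_\infty^+}^{1/p'},\label{e:k1}\\
\|T\|_{L^p(w)\to L^p(w)}&\lesssim[w]_{A_p^+}^{1/p}\bigl([\sigma]_{A_\infty^-}^{1/p}+[w]_{A_\infty^+}^{1/p'}\bigr).\label{e:k2}
\end{align}
One sided martingale transforms satisfy \eqref{e:k1}, and \eqref{e:k2} for $p=2$ \textup{(Chen, Han and Lacey \cite{CHL})}. One sided Calder\'on--Zygmund operators satisfy \eqref{e:k2} \textup{(Wu and Xie \cite{WX})}. Their resulting bound $[w]_{A_p^+}^{\max\{1,1/(p-1)\}}$ was proved independently by Lerner \cite{L26}.
\end{theorem}

Our main result removes the restriction on the dimension. All norm inequalities are understood for compactly supported functions.

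\begin{theorem}\label{t:main}
Let $T$ be a one sided Calder\'on--Zygmund operator on $\R^n$, $n\ge1$, or a one sided martingale transform. For $1<p<\infty$ and all weights $w,\sigma$,
\begin{align}
\|T_\sharp(\sigma\,\cdot)\|_{L^p(\sigma)\to L^p(w)}&\lesssim[w,\sigma]_{A_p^+}^{1/p}\bigl([\sigma]_\infty^{1/p}+[w]_\infty^{1/p'}\bigr),\label{e:strong}\\
\|T_\sharp(\sigma\,\cdot)\|_{L^p(\sigma)\to L^{p,\infty}(w)}&\lesssim[w,\sigma]_{A_p^+}^{1/p}[w]_\infty^{1/p'}.\label{e:weak}
\end{align}
In the one weight case,
\begin{equation}\label{e:one}
\|T_\sharp\|_{L^p(w)\to L^p(w)}\lesssim[w]_{A_p^+}^{\max\{1,\frac1{p-1}\}},\qquad
\|T_\sharp\|_{L^p(w)\to L^{p,\infty}(w)}\lesssim[w]_{A_p^+}.
\end{equation}
The same bounds hold for $T$.
\end{theorem}

The strong type exponent in \eqref{e:one} is optimal in every dimension. For $n=1$, the theorem adds to Theorem~\ref{t:known} two independent weights, smaller $A_\infty$ constants, the strong type for $T_\sharp$, and \eqref{e:k1} for singular integrals.

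Green, Petrov and Wick \cite{GPW} point out that for $n\ge2$ it is unknown whether $w\in A_2^+$ gives boundedness at all. Following Hyt\"onen and Ros\'en \cite{HR}, they admit a larger class of kernels, for which the smoothness condition only compares values of $K$ inside the region $\{(x,y):y_n>x_n\}$. We call these \emph{one sided operators with a jump}. For them the answer is negative, but only at an endpoint.

\begin{theorem}\label{t:jump}
Let $n\ge2$ and $1<p<\infty$.
\begin{enumerate}
\item There are a one sided convolution operator with a jump and a weight $w\in A_p^+$ such that the operator does not map $L^p(w)$ to $L^{p,\infty}(w)$.
\item Every one sided operator with a jump satisfies \eqref{e:strong} and \eqref{e:weak} with $[w,\sigma]_{A_p^+}^{1/p}$ replaced by $s'[w^s,\sigma^s]_{A_p^+}^{1/(sp)}$, for each $s>1$. In particular it is bounded on $L^p(w)$ if $w^s\in A_p^+$ for some $s>1$.
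\end{enumerate}
\end{theorem}

Half spaces play no special role in our proof. Let $\Gamma\subsetneq\R^n$ be a closed cone with non-empty interior, not necessarily convex. Say that $T$ is \emph{supported in $\Gamma$} if $K(x,y)=0$ for $y-x\notin\Gamma$. Put $\|z\|=\max_i|z_i|$, and measure $\dist$ in this norm. For $L>0$ and $k\ge1$ let
\[
\Gamma(L,k)=\{z:\|z\|\le L,\ \dist(z,\Gamma^c)\ge2^{-k}L\},
\]
and let $N_k$ be the best constant in the single scale inequalities
\begin{equation}\label{e:Nk}
\Bigl\|L^{-n}\int_{\Gamma(L,k)}(\sigma f)(\cdot+z)\,dz\Bigr\|_{L^p(w)}\le N_k\|f\|_{L^p(\sigma)},\qquad L>0 .
\end{equation}

\begin{theorem}\label{t:cone}
A Calder\'on--Zygmund operator supported in $\Gamma$ satisfies \eqref{e:strong} and \eqref{e:weak} with $[w,\sigma]_{A_p^+}^{1/p}$ replaced by $\mathcal N=\sum_{k\ge1}\omega(2^{-k})N_{4k}$.
\end{theorem}

\begin{corollary}\label{c:cone}
\textup{(1)} Let $\Gamma_m=\{z:z_i\ge0\text{ for }i>n-m\}$, where $1\le m\le n$. In \eqref{e:Ap} take $Q^\pm=Q\cap(c_Q\pm\Gamma_m)$, with $c_Q$ the center of $Q$. Then \eqref{e:strong}--\eqref{e:one} hold for every Calder\'on--Zygmund operator supported in $\Gamma_m$ with $\int_0^1\omega(t)\log^{m-1}(e/t)\,dt/t<\infty$.

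\textup{(2)} Let $\Gamma$ be any cone as above, and $\sigma=w^{1-p'}$. All Calder\'on--Zygmund operators with H\"older kernels supported in $\Gamma$ are bounded on $L^p(w)$ if and only if $\sup_k2^{-\eta k}N_k<\infty$ for every $\eta>0$.
\end{corollary}

Concerning the proof, the arguments on the line rely on one sided maximal functions, and for $n\ge2$ the relevant bounds are false (see \S\ref{s:comp}). We sort the cubes according to the weights instead. If the \emph{two sided} product $\la w\ra_Q\la\sigma\ra_Q^{p-1}$ is at most a constant times $[w,\sigma]_{A_p^+}$, we take one step of the ordinary sparse algorithm. Otherwise we remove a single scale of the operator and estimate it by absolute values. Near a cube of the second kind both weights are far from constant. By strict concavity, these cubes obey the packing estimates of a sparse collection, although they need not be sparse. One lemma then sums the cubes of both kinds.

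\bigskip
One sided weights were introduced by Sawyer \cite{S}. Aimar, Forzani and Mart\'in-Reyes \cite{AFM} proved qualitative bounds for singular integrals, and Mart\'in-Reyes and de la Torre \cite{MT} proved sharp bounds for the maximal function. The one sided analog of the theorems of Hyt\"onen \cite{H} and Hyt\"onen and Lacey \cite{HL} was conjectured in \cite{CHL}. On the line it was proved for $p=2$ up to a logarithm in \cite{GPW}, and then in \cite{L26,WX}. In higher dimensions, \cite{HR} gives a causal sparse bound, which does not yield $A_p^+$ estimates. The weights attached to the orthant $\Gamma_n$ have been studied in connection with the maximal function; see \cite{FMO} for $n=2$, and \cite{W} for a negative two weight result when $n\ge3$. Some of these papers use the opposite orientation.

\section{Background}

Implied constants depend on $n$, $p$, $\Gamma$ and the Calder\'on--Zygmund data of $T$. They never depend on the weights, or on $k$ and $s$. For Theorems~\ref{t:main} and~\ref{t:jump} the cone is $\Gamma_1$. We write $\ell(Q)$ for the side length, $\ch_k(Q)$ for the dyadic subcubes of side $2^{-k}\ell(Q)$, and $Q^{(k)}$ for the $k$th ancestor.

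We need Muckenhoupt's weighted Hardy inequality \cite{M}. The form below follows from the one on the line by integrating out $x'$ and using Jensen's inequality.

\begin{proposition}\label{p:hardy}
For bounded measurable $X,Y\subset\R^n$, the operator $f\mapsto\one_X(x)\int_{Y\cap\{y_n>x_n\}}f\sigma\,dy$ maps $L^p(\sigma)$ to $L^p(w)$ with norm at most
\[
C_p\sup_{\tau}w(X\cap\{x_n<\tau\})^{1/p}\sigma(Y\cap\{y_n>\tau\})^{1/p'} .
\]
\end{proposition}

\begin{lemma}\label{l:orthant}
For $\Gamma=\Gamma_m$ and the characteristic of Corollary~\ref{c:cone}, we have $N_k\lesssim k^{m-1}[w,\sigma]_{A_p^+}^{1/p}$.
\end{lemma}

\begin{proof}
The cubes of side $4L$ with corners in $2L\mathbb Z^n$ have bounded overlap, and any two points with $\|x-y\|\le L$ lie in one of them. So we may restrict $x$ and $y=x+z$ in \eqref{e:Nk} to one such cube $R$. We have $y_i-x_i\ge2^{-k}L$ for $i>n-m$. For $n-m<i<n$, let $I_i$ be the smallest dyadic subinterval of the $i$th side of $R$ containing $x_i$ and $y_i$. Then $x_i\in I_i^-$, $y_i\in I_i^+$, and $|I_i|$ takes at most $k+3$ values.

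Fix these $m-1$ lengths. The operator is then dominated by $L^{-n}$ times a direct sum, over the choices of the $I_i$, of the operators in Proposition~\ref{p:hardy} with
\[
X=\{x\in R:x_i\in I_i^-\text{ for }n-m<i<n\},\qquad Y=\{y\in R:y_i\in I_i^+\text{ for }n-m<i<n\}.
\]
If $X\cap\{x_n<\tau\}$ and $Y\cap\{y_n>\tau\}$ are non-empty, they lie in $Q^-$ and $Q^+$ for a cube $Q$ of side $8L$. So each summand has norm $\lesssim L^n[w,\sigma]_{A_p^+}^{1/p}$.
\end{proof}

Fix $v\in\mathbb Z^n$ with $\dist(v,\Gamma^c)\ge2$, and an even integer $k_0$ that is large in terms of $n$ and $v$. For a cube $R$ of side $\ell$ we have $(R+\ell v)-R\subset\Gamma((\|v\|+1)\ell,k_0)$. Testing \eqref{e:Nk} on the indicator of $R+\ell v$ gives
\begin{equation}\label{e:B}
B:=\sup_R\,\la w\ra_R\la\sigma\ra_{R+\ell(R)v}^{p-1}\lesssim N_{k_0}^p .
\end{equation}
Lebesgue differentiation shows that $w\sigma^{p-1}\le B$ a.e., and also that $[w]_\infty\gtrsim1$. It is standard that $|Th|\le T_\sharp h+C|h|$ a.e.\ \cite{G}. Since $\|\sigma f\|_{L^p(w)}\le B^{1/p}\|f\|_{L^p(\sigma)}$, our bounds for $T_\sharp$ pass to $T$.

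\begin{lemma}\label{l:Ainfty}
In the one weight case, $[w]_\infty\lesssim B$ and $[\sigma]_\infty\lesssim B^{p'-1}$. For $n=1$ and any weight, $[w]_\infty\lesssim\min\{[w]_{A_\infty^+},[w]_{A_\infty^-}\}$.
\end{lemma}

\begin{proof}
Fix $Q$. Suppose that $e\in\R^n$ and $u\ge0$ satisfy $\la w\ra_R\le\la u^{1/2}\ra_{R+\ell(R)e}^2$ whenever both cubes lie in $3Q$. Then $M(w\one_Q)\lesssim_e\la w\ra_Q+M(u^{1/2}\one_{3Q})^2$ on $Q$, and so
\[
\int_QM(w\one_Q)\lesssim_e w(Q)+\int_{3Q}u .
\]
In the one weight case $B\ge1$, and Jensen's inequality gives $\la\sigma\ra_R^{1-p}\le\la w^{1/2}\ra_R^2$. So we may take $e=v$ and $u=Bw$. On the line we may take $e=1$ and $u=M_-(w\one_{3Q})$. The other assertions are symmetric.
\end{proof}

We use the $3^n$ dyadic grids $\{2^{-j}([0,1)^n+m+(-1)^jt):j\in\mathbb Z,\ m\in\mathbb Z^n\}$, where $t\in\{0,\frac13,\frac23\}^n$. Let $\kappa=2\|v\|+5$, and fix an integer $r$ with $2^r>3(\kappa+1)$. A cube $R$ in one of these grids is \emph{interior} if $\kappa R\subset R^{(r)}$. The next lemma is a variant of one in \cite{HLP}.

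\begin{lemma}\label{l:grid}
Every cube $Q$ lies in an interior cube $R$ with $\ell(R)\le6\ell(Q)$.
\end{lemma}

\begin{proof}
It suffices to treat one coordinate. Let $L\in(3\ell(Q),6\ell(Q)]$ be a power of $2$. The endpoints of the intervals of length $L$ in the three grids partition $\frac L3\mathbb Z$. So at most one grid has such an endpoint in $\overline Q$. Likewise, at most one grid has an endpoint of an interval of length $2^rL$ in the closed interval $J$ of length $(\kappa+1)L$ concentric with $Q$. In a remaining grid, $Q$ lies in an interval $R$ of length $L$, and $\kappa R\subset J\subset R^{(r)}$.
\end{proof}

Finally, we recall the recursive step in the sparse bounds of Lacey \cite{La} and Lerner \cite{L16}. Fix a compactly supported $h\in L^1$ and $\epsilon>0$. For a Calder\'on--Zygmund operator, let $U_Q=\one_QT_\sharp(h\one_{3Q})$. For a martingale transform and dyadic $Q$, let $U_Q$ be the maximal truncation of $\sum_{I\subset Q}\varepsilon_I\la h,h_{I^+}\ra h_{I^-}$. In both cases restrict the supremum to $\delta\ge\epsilon$, so that $U_Q=0$ for small $Q$. In the two cases, put
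\[
D_Q(x)=\one_Q(x)\int_{\{y\in3Q:\|x-y\|\ge\ell(Q)/2\}}|K(x,y)h(y)|\,dy,\qquad D_Q=\one_{Q^-}\la|h|\ra_{Q^+}.
\]
The triangle inequality gives the \emph{short step}
\begin{equation}\label{e:short}
U_Q\le D_Q+\sum_{P\in\ch_1(Q)}U_P .
\end{equation}

\begin{lemma}[The long step]\label{l:long}
There are disjoint dyadic subcubes $P$ of $Q$ with $\sum|P|\le\frac12|Q|$ and $U_Q\le C\la|h|\ra_{3Q}\one_Q+\sum_PU_P$ a.e.
\end{lemma}

\begin{proof}
Let $T$ be a Calder\'on--Zygmund operator and $h_0=h\one_{3Q}$. We use two standard facts (see \cite{HRT}): $T_\sharp$ is of weak type $(1,1)$, and
\begin{equation}\label{e:osc}
\int_{|y-z|>2|x-z|}|K(x,y)-K(z,y)|\,|h_0(y)|\,dy\lesssim Mh_0(z).
\end{equation}
For large $C$, the set $Z=\{x\in Q:T_\sharp h_0+Mh_0>C\la|h|\ra_{3Q}\}$ has measure at most $2^{-n-2}|Q|$. Let $P$ run over the maximal dyadic subcubes with $|P\cap Z|>2^{-n-1}|P|$. They cover almost all of $Z$, their total measure is at most $\frac12|Q|$, and each contains a point $z\notin Z$.

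For $x\in P$, compare the truncation of $T(h_0\one_{(3P)^c})$ at $x$ and radius $\delta$ with that of $Th_0$ at $z$ and radius $\max\{\delta,4\sqrt n\,\ell(P)\}$. By \eqref{e:osc} and the size of $K$, they differ by $O(Mh_0(z))$. Hence $U_Q\le U_P+C'\la|h|\ra_{3Q}$ on $P$.

For a martingale transform, $T_\sharp h\le M(Th)$ gives the $L^2$ bound. If $b$ has mean zero and is supported in a dyadic $P$, then $T_\sharp b$ is supported in $P^{(1)}$. So $T_\sharp$ is of weak type $(1,1)$, by the Calder\'on--Zygmund decomposition. Discard the terms with $I\not\subset Q$, and define $Z$ and $P$ as before. On $P$, the terms with $I\supset P^{(2)}$ are constant, so their truncated sums are at most $T_\sharp h_0(z)$. The term $I=P^{(1)}$ is at most $2Mh_0(z)$.
\end{proof}

\section{The Packing Lemma}

Fix one of the grids, $\mathcal D$, and assume $B<\infty$. Write $\rho_R=\la w\ra_R\la\sigma\ra_R^{p-1}$ for the two sided $A_p$ product.

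\begin{definition}
A cube $R$ is \emph{steep} if it is interior and $\rho_R>2^{(rn+1)p}B$. A collection $\mathcal F\subset\mathcal D$ is \emph{thin} if, for all $\alpha,\beta\ge0$ with $0<\alpha+\beta<1$ and all $P\in\mathcal D$,
\begin{equation}\label{e:thin}
\sum_{R\in\mathcal F,\,R\subset P}\Phi(R)\lesssim_{\alpha,\beta}\Phi(P),\qquad\Phi(R)=|R|\la\sigma\ra_R^\alpha\la w\ra_R^\beta .
\end{equation}
It is \emph{sparse} if there are disjoint sets $V_R\subset R$, $R\in\mathcal F$, with $|V_R|\gtrsim|R|$.
\end{definition}

\begin{lemma}\label{l:pack}
Sparse collections are thin. The collection of all steep cubes in $\mathcal D$ is thin.
\end{lemma}

The first assertion is well known, see \cite{H14}. The second is where the one sided condition is used. On the line, \cite[Lemma 2.4]{WX} also uses convexity to pack intervals whose neighboring averages differ.

\begin{proof}
For a sparse collection, the sum in \eqref{e:thin} is $\lesssim\int_PM(\sigma\one_P)^\alpha M(w\one_P)^\beta$. This is $\lesssim\Phi(P)$ by the inequalities of H\"older and Kolmogorov.

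Let $R$ be steep and $S=R^{(r)}$. The cubes $R\pm\ell(R)v$ belong to $\ch_r(S)$. By \eqref{e:B} and steepness,
\[
\la\sigma\ra_{R+\ell(R)v}\le2^{-rn-1}\la\sigma\ra_R\le\tfrac12\la\sigma\ra_S,\qquad
\la w\ra_{R-\ell(R)v}\le2^{-rn-1}\la w\ra_R\le\tfrac12\la w\ra_S .
\]
By symmetry we may assume $\alpha>0$. Let $\gamma=\alpha/(1-\beta)\in(0,1)$. The numbers $u_J=\la\sigma\ra_J/\la\sigma\ra_S$, $J\in\ch_r(S)$, have mean $1$, and one of them is at most $\frac12$. Now $u^\gamma\le1+\gamma(u-1)$, with a gap of at least some $c_\gamma>0$ when $u\le\frac12$. So the mean of $u_J^\gamma$ is at most $1-2^{-rn}c_\gamma$. H\"older's inequality gives, with $c=c(\alpha,\beta,r,n)>0$,
\begin{equation}\label{e:drop}
\sum_{J\in\ch_r(S)}\Phi(J)\le w(S)^\beta\Bigl(\sum_{J\in\ch_r(S)}|J|\la\sigma\ra_J^\gamma\Bigr)^{1-\beta}\le(1-c)\Phi(S).
\end{equation}
For an arbitrary $S\in\mathcal D$, the same inequality holds with $c=0$, and for any generation of descendants.

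Put $\Sigma_j=\sum_{S\in\ch_j(P)}\Phi(S)$. This sequence decreases from $\Sigma_0=\Phi(P)$. By \eqref{e:drop}, the steep cubes in $\ch_{j+r}(P)$ contribute at most $c^{-1}(\Sigma_j-\Sigma_{j+r})$ to \eqref{e:thin}. The sum over $j\ge0$ telescopes, and is at most $c^{-1}r\Phi(P)$. The first $r$ generations contribute at most $r\Phi(P)$.
\end{proof}

\begin{lemma}\label{l:carleson}
Let $\mathcal F$ be a thin collection of interior cubes, $P\in\mathcal D$ and $\lambda>0$. With all sums restricted to $R\in\mathcal F$, $R\subset P$, we have
\begin{gather}
\sum_{\lambda<\la\sigma\ra_R\le2\lambda}\sigma(R)\lesssim\lambda\,|P\cap\{M(\sigma\one_P)>\lambda\}|\lesssim\sigma(P),\label{e:c1}\\
\sum\sigma(R)\lesssim[\sigma]_\infty\sigma(P),\qquad\sum w(R)\lesssim[w]_\infty w(P),\label{e:c2}\\
\sum_{\lambda<\rho_R\le2\lambda}\sigma(R)^{1/p}w(R)^{1/p'}\lesssim\sigma(P)^{1/p}w(P)^{1/p'}.\label{e:c3}
\end{gather}
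\end{lemma}

\begin{proof}
Apply \eqref{e:thin} with $(\alpha,\beta)=(\frac12,0)$ to each maximal cube in the sum \eqref{e:c1}. It shows that $\sum|R|$ is at most a constant times the measure of the union of these cubes. This proves \eqref{e:c1}.

Summing \eqref{e:c1} over $\lambda=2^j$ gives, for every $W\in\mathcal D$,
\[
\sum_{R\in\mathcal F,\,R\subset W}\sigma(R)\lesssim\int_WM(\sigma\one_W)\le[\sigma]_\infty\sigma(3W).
\]
In \eqref{e:c2}, the cubes with $\ell(R)>2^{-r}\ell(P)$ contribute at most $r\sigma(P)$. The others are interior, so they satisfy $5R\subset P$. Each of them therefore lies in a maximal $W\in\mathcal D$ with $5W\subset P$. On $3W$ the distance to $P^c$ is between $\ell(W)$ and $10\ell(W)$, so the cubes $3W\subset P$ have bounded overlap. This proves \eqref{e:c2} for $\sigma$, and the same argument applies to $w$.

For \eqref{e:c3}, choose $\eta>0$ so small that $\alpha=\frac1p-\eta(p-1)$ and $\beta=\frac1{p'}-\eta$ are positive. Then $\alpha+\beta<1$, and $\sigma(R)^{1/p}w(R)^{1/p'}=\rho_R^\eta\Phi(R)$. By \eqref{e:thin}, the sum is at most a constant times the sum over its maximal cubes. These are disjoint, and H\"older's inequality finishes the proof.
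\end{proof}

\section{The Summation Lemma}

\begin{lemma}\label{l:sum}
Let $\mathcal F\subset\mathcal D$ be a finite, thin collection of interior cubes, and $k\ge1$. For $R\in\mathcal F$, let $E_R$ be a union of products $P\times P'$ with $P,P'\in\ch_k(R)$, and set
\[
A_Rh(x)=\frac1{|R|}\int\one_{E_R}(x,y)h(y)\,dy .
\]
Suppose that $\|A_R(\sigma\,\cdot)\|_{L^p(\sigma)\to L^p(w)}\le N$ for all $R\in\mathcal F$. Then $A=\sum_RA_R$ satisfies
\begin{align*}
\|A(\sigma\,\cdot)\|_{L^p(\sigma)\to L^p(w)}&\lesssim kN\bigl([\sigma]_\infty^{1/p}+[w]_\infty^{1/p'}\bigr),\\
\|A(\sigma\,\cdot)\|_{L^p(\sigma)\to L^{p,\infty}(w)}&\lesssim kN[w]_\infty^{1/p'}.
\end{align*}
\end{lemma}

Linear growth in $k$ is what allows us to reach the Dini condition. The proof combines the sorting of cubes by their $A_p$ product, from \cite{LPR,CHL}, with a parallel corona, as in \cite{H14}.

\begin{proof}
Write $\Lambda_R(f,g)=\int A_R(\sigma f)\,g\,w\,dx$. Testing the hypothesis on $\one_{P'}$ gives
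\begin{equation}\label{e:rank}
w(P)\sigma(P')^{p-1}\le N^p|R|^p\qquad\text{for }P\times P'\subset E_R .
\end{equation}

\emph{Two local estimates.} We claim that for $S\in\mathcal D$ and $\mu>0$,
\begin{align}
\sum_{R\in\mathcal F,\,R\subset S}\Lambda_R(1,1)&\lesssim kN\sigma(S)^{1/p}w(S)^{1/p'},\label{e:loc1}\\
\sum_{R\in\mathcal F,\,R\subset S}w(\{A_R\sigma>\mu\})&\lesssim kN^p\mu^{-p}\sigma(S).\label{e:loc2}
\end{align}
For \eqref{e:loc1}, let $t=\rho_R/N^p$ and $\theta=\min\{1,\frac1{p-1}\}>\frac1p$. Trivially,
\[
\Lambda_R(1,1)\le\frac{w(R)\sigma(R)}{|R|}=Nt^{1/p}\sigma(R)^{1/p}w(R)^{1/p'}.
\]
For each of the at most $4^{kn}$ products in $E_R$, \eqref{e:rank} gives
\[
w(P)\sigma(P')\le(N|R|)^{p\theta}w(R)^{1-\theta}\sigma(R)^{1-\theta(p-1)}=t^{-\theta}w(R)\sigma(R).
\]
Together with the hypothesis, these bounds show that
\[
\Lambda_R(1,1)\le N\min\{t^{1/p},\,1,\,4^{kn}t^{1/p-\theta}\}\,\sigma(R)^{1/p}w(R)^{1/p'}.
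\]
The sum of this minimum over $t=2^j$, $j\in\mathbb Z$, is $O(k)$. So \eqref{e:loc1} follows from \eqref{e:c3}.

For \eqref{e:loc2}, let $t=\la\sigma\ra_R/\mu$. The set $\{A_R\sigma>\mu\}$ is empty if $t\le1$, and it always has $w$ measure at most $N^p\mu^{-p}\sigma(R)$. It is a union of at most $2^{kn}$ cubes $P\in\ch_k(R)$. For each of them there is $P'$ with $P\times P'\subset E_R$ and $\sigma(P')>2^{-kn}\mu|R|$. By \eqref{e:rank}, $w(P)\le2^{kn(p-1)}N^p\mu^{1-p}|R|$. Hence
\[
w(\{A_R\sigma>\mu\})\le\one_{t>1}\min\{1,2^{knp}/t\}\,N^p\mu^{-p}\sigma(R),
\]
and \eqref{e:loc2} follows from \eqref{e:c1}.

\emph{The corona.} Let $f,g\ge0$, with $\|f\|_{L^p(\sigma)}=1$. Write $\la f\ra^\sigma_P$ for the $\sigma$-average, taken to be $0$ if $\sigma(P)=0$. The stopping cubes of $f$ start with the maximal cubes of $\mathcal F$. The stopping children of $F$ are the maximal $F'\subset F$ in $\mathcal D$ with $\la f\ra^\sigma_{F'}>2\la f\ra_F^\sigma$. Let $\pi_fP$ be the minimal stopping cube containing $P$, and $a(P)=\la f\ra^\sigma_{\pi_fP}$. Define the stopping cubes $G$ of $g$, the map $\pi_g$, and $b(P)$ in the same way, using $w$. The dyadic maximal theorem gives
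\[
\sum_Fa(F)^p\sigma(F)\lesssim1,\qquad\sum_Gb(G)^{p'}w(G)\lesssim\|g\|_{L^{p'}(w)}^{p'}.
\]
From this and \eqref{e:c2},
\begin{equation}\label{e:emb}
\sum_{R\in\mathcal F}a(R)^p\sigma(R)\lesssim[\sigma]_\infty,\qquad
\sum_{R\in\mathcal F}b(R)^{p'}w(R)\lesssim[w]_\infty\|g\|_{L^{p'}(w)}^{p'}.
\end{equation}

Let $f_R=\sum a(P)\one_P$, the sum being over $P\in\ch_k(R)$ with $\pi_fP\subsetneq R$. Define $g_R$ likewise. A stopping cube can occur as $\pi_fP$ in $f_R$ only if $R$ is one of its first $k$ ancestors. Therefore
\begin{equation}\label{e:fR}
\sum_R\|f_R\|_{L^p(\sigma)}^p\lesssim k,\qquad\sum_R\|g_R\|_{L^{p'}(w)}^{p'}\lesssim k\|g\|_{L^{p'}(w)}^{p'}.
\end{equation}
The form $\Lambda_R$ depends only on averages over the cubes $P\in\ch_k(R)$, and $\la f\ra_P^\sigma\le2(a(R)+f_R)$ on $P$. So $\sum_R\Lambda_R(f,g)\le4(\mathrm I+\mathrm{II}+\mathrm{III})$, where
\begin{gather*}
\mathrm I=\sum_Ra(R)b(R)\Lambda_R(1,1),\qquad
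\mathrm{II}=\sum_Ra(R)\Lambda_R(1,g_R),\\
\mathrm{III}=\sum_R\Lambda_R(f_R,b(R)+g_R).
\end{gather*}
The hypothesis, H\"older's inequality, \eqref{e:emb} and \eqref{e:fR} give
\begin{equation}\label{e:easy}
\mathrm{II}\lesssim kN[\sigma]_\infty^{1/p}\|g\|_{L^{p'}(w)},\qquad
\mathrm{III}\lesssim kN[w]_\infty^{1/p'}\|g\|_{L^{p'}(w)}.
\end{equation}

\emph{The strong type.} Consider the terms of $\mathrm I$ with $\pi_gR\subset\pi_fR$. Those with $\pi_gR=G$ all have $a(R)=a(G)$. Let $\mathcal R_G$ consist of the maximal cubes among them. By \eqref{e:loc1}, these terms sum to at most a constant times
\begin{align*}
&kN\sum_G\sum_{R\in\mathcal R_G}a(R)\sigma(R)^{1/p}\,b(G)w(R)^{1/p'}\\
&\qquad\le kN\Bigl(\sum_{R\in\mathcal F}a(R)^p\sigma(R)\Bigr)^{1/p}\Bigl(\sum_Gb(G)^{p'}w(G)\Bigr)^{1/p'}
\lesssim kN[\sigma]_\infty^{1/p}\|g\|_{L^{p'}(w)}.
\end{align*}
The remaining terms are symmetric, and give $[w]_\infty^{1/p'}$ in place of $[\sigma]_\infty^{1/p}$.

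\emph{The weak type.} It suffices to take $g=\one_H$ with $w(H)<\infty$, and to bound $\mathrm I$ and $\mathrm{II}$ by $kN[w]_\infty^{1/p'}w(H)^{1/p'}$. For $j\ge0$, let $\mathcal G_j$ be the set of stopping cubes with $2^{-j-1}<b(G)\le2^{-j}$. These cubes are disjoint, and their union $O_j$ satisfies $w(O_j)\le2^{j+1}w(H)$.

Let $\mathcal R_{F,j}$ consist of the maximal $R\in\mathcal F$ with $\pi_fR=F$ and $\pi_gR\in\mathcal G_j$. By \eqref{e:loc1}, H\"older's inequality and \eqref{e:c2},
\begin{align*}
\mathrm I&\lesssim kN\sum_j2^{-j}\sum_Fa(F)\sigma(F)^{1/p}\Bigl(\sum_{R\in\mathcal R_{F,j}}w(R)\Bigr)^{1/p'}\\
&\lesssim kN\sum_j2^{-j}\bigl([w]_\infty w(O_j)\bigr)^{1/p'}\lesssim kN[w]_\infty^{1/p'}w(H)^{1/p'}.
\end{align*}

For $\mathrm{II}$, let $O_{j,R}$ be the union of the $G\in\mathcal G_j$ that have $R$ among their first $k$ ancestors. Then $g_R\le\sum_j2^{-j}\one_{O_{j,R}}$, and $\sum_R\one_{O_{j,R}}\le k\one_{O_j}$. Put $u_R=a(R)A_R\sigma$. Apply \eqref{e:loc2} with $S=F$ and $\mu=\lambda/a(F)$, and sum over $F$. This gives $\sum_Rw(\{u_R>\lambda\})\lesssim kN^p\lambda^{-p}$. Hence
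\begin{align*}
\mathrm{II}&\le\sum_j2^{-j}\int_0^\infty\sum_Rw(O_{j,R}\cap\{u_R>\lambda\})\,d\lambda\\
&\lesssim k\sum_j2^{-j}\int_0^\infty\min\{w(O_j),N^p\lambda^{-p}\}\,d\lambda\lesssim kNw(H)^{1/p'}.\qedhere
\end{align*}
\end{proof}

\section{Proofs of the Theorems}

Let $\mathcal X$ denote either $L^p(w)$ or $L^{p,\infty}(w)$, the latter with an equivalent norm. Let $\mathcal A$ denote $[\sigma]_\infty^{1/p}+[w]_\infty^{1/p'}$ or $[w]_\infty^{1/p'}$, respectively. Take a compactly supported $f$ with $\|f\|_{L^p(\sigma)}=1$, and put $h=\sigma f\in L^1$. It suffices to bound $\|U_{Q_0}\|_{\mathcal X}$ uniformly in $\epsilon$ and $Q_0$. Indeed, we can then let $\epsilon\to0$ and let $Q_0$ exhaust $\R^n$, or each half line in the martingale case.

For each dyadic subcube $Q$ of $Q_0$, choose by Lemma~\ref{l:grid} an interior cube $R(Q)\supset3Q$ with $\ell(R(Q))\le18\ell(Q)$. Starting at $Q_0$, expand $U_Q$ by the short step \eqref{e:short} if $R(Q)$ is steep, and by the long step, Lemma~\ref{l:long}, if it is not. Discard cubes that are so small that $U_Q=0$. After finitely many steps we obtain
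\begin{equation}\label{e:dom}
U_{Q_0}\le C\sum_{Q\in\mathcal S}\la|h|\ra_{3Q}\one_Q+\sum_{Q\in\mathcal T}D_Q\qquad\text{a.e.},
\end{equation}
where $\mathcal S$ and $\mathcal T$ are the cubes at which a long and a short step was taken. The collection $\mathcal S$ is sparse, since the part of $Q\in\mathcal S$ outside the cubes of Lemma~\ref{l:long} meets no later cube.

The map $Q\mapsto R(Q)$ has bounded multiplicity. After splitting $\mathcal S$ and $\mathcal T$ into boundedly many parts, we may assume that it is injective and takes values in one grid. By Lemma~\ref{l:pack}, both $R(\mathcal S)$ and $R(\mathcal T)$ are thin.

For $Q\in\mathcal S$ and $R=R(Q)$, take $E_R=R\times R$ and $k=1$. Then $\la|h|\ra_{3Q}\one_Q\lesssim A_R|h|$, and $A_R(\sigma\,\cdot)$ has norm $\rho_R^{1/p}\lesssim B^{1/p}$, because $R$ is not steep. By Lemma~\ref{l:sum}, the first sum in \eqref{e:dom} has norm $\lesssim B^{1/p}\mathcal A$. In each of the proofs below it remains to treat the second sum.

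\begin{proof}[Proof of Theorem~\ref{t:cone}]
Let $Q\in\mathcal T$, $R=R(Q)$ and $\ell=\ell(R)$. Let $E_{R,k}$ be the union of the products $P\times P'$, with $P,P'\in\ch_k(R)$, such that $\dist(P'-P,\Gamma^c)\ge2^{-k}\ell$. These sets increase with $k$. On $E_{R,k}$ we have $y-x\in\Gamma(\ell,k)$, so the corresponding operator $A_{R,k}(\sigma\,\cdot)$ has norm at most $N_k$. Moreover,
\begin{equation}\label{e:near}
\dist(y-x,\Gamma^c)<3\cdot2^{-k}\ell\qquad\text{for }(x,y)\in(R\times R)\setminus E_{R,k}.
\end{equation}

The pairs $(x,y)$ that occur in $D_Q$ lie in $R\times R$ and satisfy $|x-y|\ge\ell/36$. Thus $|K(x,y)|\lesssim|R|^{-1}$. If such a pair is not in $E_{R,k}$, and $k\ge k_0$, then \eqref{e:near} gives a point $\tilde y$ with $K(x,\tilde y)=0$ and $\|y-\tilde y\|<3\cdot2^{-k}\ell$. By \eqref{e:smooth} and subadditivity, $|K(x,y)|\lesssim\omega(2^{-k})|R|^{-1}$. With $k_j=2^jk_0$, we conclude that
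\[
D_Q\lesssim A_{R,k_0}|h|+\sum_{j\ge0}\omega(2^{-k_j})A_{R,k_{j+1}}|h| .
\]
(Lacunary groupings of scales are used in the same spirit in \cite{HRT}.) Lemma~\ref{l:sum} gives
\[
\Bigl\|\sum_{Q\in\mathcal T}D_Q\Bigr\|_{\mathcal X}\lesssim\Bigl(N_{k_0}+\sum_{j\ge0}k_{j+1}\omega(2^{-k_j})N_{k_{j+1}}\Bigr)\mathcal A .
\]
For $k_j/2<k\le k_j$ we have $\omega(2^{-k_j})N_{k_{j+1}}\le\omega(2^{-k})N_{4k}$. So the sum over $j$ is at most $4\mathcal N$. Also $B^{1/p}\lesssim N_{k_0}\lesssim\mathcal N$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Lemma~\ref{l:orthant} with $m=1$ gives $N_k\lesssim[w,\sigma]_{A_p^+}^{1/p}$ for all $k$. By the Dini condition, $\mathcal N\lesssim[w,\sigma]_{A_p^+}^{1/p}$. This proves \eqref{e:strong} and \eqref{e:weak} for Calder\'on--Zygmund operators.

For a martingale transform, let $I\in\mathcal T$ and $R=R(I)$. Split $I^-\times I^+$ into the sets where $2^{-j-1}|I|<y-x\le2^{-j}|I|$, for $j\ge0$. Let $E_R^j$ be the union of the products $P\times P'$, with $P,P'\in\ch_{j+7}(R)$, that meet the $j$th set. Then $D_I\lesssim\sum_jA_R^j|h|$, where $A_R^j$ is the operator associated with $E_R^j$.

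The intervals $P,P'$ are shorter than $2^{-j-2}|I|$. So on $E_R^j$ we have $x<y$, and both points are within $2^{1-j}|I|$ of the center of $I$. By Proposition~\ref{p:hardy}, $A_R^j(\sigma\,\cdot)$ has norm $\lesssim2^{-j}[w,\sigma]_{A_p^+}^{1/p}$. Apply Lemma~\ref{l:sum} for each $j$, and note that $\sum_j(j+7)2^{-j}<\infty$.

Finally, \eqref{e:one} follows from \eqref{e:strong}, \eqref{e:weak} and Lemma~\ref{l:Ainfty}, since $B\lesssim[w]_{A_p^+}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cone}]
Part (1), and the sufficiency in part (2), follow from Theorem~\ref{t:cone} and Lemmas~\ref{l:orthant} and~\ref{l:Ainfty}.

For the necessity, suppose that $\sup_k2^{-3\eta k}N_k=\infty$ for some $0<\eta<1$. Choose integers $m_1<m_2<\cdots$ and radii $L_i$ such that the operator in \eqref{e:Nk} with $(L,k)=(L_i,m_i)$ has norm at least $2^{3\eta m_i}$. The function $\psi(z)=\dist(z,\Gamma^c)^\eta(2-\|z\|)_+$ is $\eta$-H\"older and compactly supported in $\Gamma$, and $\psi\ge2^{-\eta k}$ on $\Gamma(1,k)$. Hence
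\[
K(x,y)=\sum_i2^{-\eta m_i}L_i^{-n}\psi\bigl((y-x)/L_i\bigr)
\]
is a non-negative, integrable convolution kernel. It defines a Calder\'on--Zygmund operator with H\"older kernel, supported in $\Gamma$. Its norm on $L^p(w)$ is at least $2^{\eta m_i}$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:jump}]
(1) We first show that
\begin{equation}\label{e:example}
w=e^{x_n}(1+|x'|)^\alpha\in A_p^+\qquad\text{for }\alpha=-(n-1+p)\text{ and for }\alpha=np-n+1 .
\end{equation}
On cubes of side $\ell\le1$ the weight is essentially constant. For $Q=Q'\times I$ of side $\ell>1$, the integrals in $x_n$ contribute a bounded factor, so that
\[
w(Q^-)\sigma(Q^+)^{p-1}\lesssim\int_{Q'}(1+|x'|)^\alpha dx'\,\Bigl(\int_{Q'}(1+|x'|)^{-\alpha/(p-1)}dx'\Bigr)^{p-1}.
\]
If $\dist(Q',0)\ge\ell$, this is $O(\ell^{(n-1)p})$. Otherwise, one of the two factors is $O(1)$ and the other is $O(\ell^{np})$. This proves \eqref{e:example}.

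Let $\Omega$ be homogeneous of degree zero with mean zero on the sphere. Take it to vanish for $z_n\le0$, to be smooth on the upper hemisphere, and to equal $1$ there near the equator. The principal value operator $T$ with kernel $\Omega(y-x)|y-x|^{-n}$ is bounded on $L^2$, and is one sided with a jump.

Take $\alpha=-(n-1+p)$. Then $\sigma\simeq(1+|y'|)^{np'-n+1}$ for $0<y_n<1$. Let $f(y)=|y'|^{-n(p'-1)}$ on $\{0<y_n<1,\ L_0<|y'|<L\}$, and $f=0$ elsewhere, where $L_0$ is a large constant. For $x\in(-1,0)^n$,
\[
T(\sigma f)(x)\simeq\int_{L_0<|y'|<L}\frac{dy'}{|y'|^{n-1}}\simeq\log\frac L{L_0}\simeq\|f\|_{L^p(\sigma)}^p=\|\sigma f\|_{L^p(w)}^p .
\]
So the weak type norm is $\gtrsim(\log(L/L_0))^{1/p'}$ for every $L>L_0$.

(2) We first recover the long step. Let $M_j$ be the maximal operator over boxes with sides $(2^j\ell,\dots,2^j\ell,\ell)$, $\ell>0$. By a linear change of variables, these operators are of weak type $(1,1)$ uniformly in $j$. So $\widetilde M=\sum_{j\ge0}2^{-j}M_j$ is of weak type $(1,1)$, as one sees from $\{\widetilde Mh>4\lambda\}\subset\bigcup_j\{M_jh>2^{j/2}\lambda\}$.

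In \eqref{e:osc}, the smoothness estimate is available, or both kernels vanish, unless $|y_n-z_n|\le|x-z|$. The part of this slab where $|y-z|\simeq2^j|x-z|$ contributes $O(2^{-j}M_jh_0(z))$. So \eqref{e:osc} holds with $\widetilde M$ in place of $M$, and likewise for the transposed kernel. In particular $K$ satisfies H\"ormander's condition, and $T$ is of weak type $(1,1)$.

For $|x-z|<\delta/2$, the truncation of $Th$ at $z$ and radius $\delta$ is at most
\[
|Th(x)|+|T(h\one_{\{|y-z|\le\delta\}})(x)|+C\widetilde Mh(z).
\]
Averaging square roots in $x$ and using Kolmogorov's inequality gives Cotlar's bound $T_\sharp h\lesssim M(|Th|^{1/2})^2+\widetilde Mh$. Hence $T_\sharp$ is of weak type $(1,1)$. Lemma~\ref{l:long} now holds with the same proof, using $\widetilde M$, and so does \eqref{e:dom}.

Put $N=[w^s,\sigma^s]_{A_p^+}^{1/(sp)}$. By H\"older's inequality and Lemma~\ref{l:orthant}, $B^{1/p}\lesssim N_{k_0}\lesssim N$. By the size of $K$, we can dominate $D_Q$ by the operators associated with the sets $E_{R,k_0}$ and $E_{R,k_{j+1}}\setminus E_{R,k_j}$, $j\ge0$. On the last set, $0<y_n-x_n<3\cdot2^{-k_j}\ell(R)$, by \eqref{e:near}. So we may localize $x$ and $y$ to boundedly overlapping horizontal slabs $X\subset R$, with $|X|\lesssim2^{-k_j}|R|$. H\"older's inequality gives
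\[
w(X\cap\{x_n<\tau\})^{1/p}\sigma(X\cap\{y_n>\tau\})^{1/p'}\lesssim N|R|^{1/s}|X|^{1/s'}\lesssim2^{-k_j/s'}N|R| .
\]
By Proposition~\ref{p:hardy}, the $j$th operator has norm $\lesssim2^{-k_j/s'}N$. Now apply Lemma~\ref{l:sum}, and use $\sum_jk_{j+1}2^{-k_j/s'}\lesssim s'$. The one weight assertion follows from Lemma~\ref{l:Ainfty}.
\end{proof}

\section{Complements}\label{s:comp}
\newcounter{para}
\newcommand\mypara{\par\medskip\refstepcounter{para}\textbf{\thepara.}\space}

\mypara The strong type exponent in \eqref{e:one} is optimal. For $n=1$ see \cite{L26,WX}. For $n\ge2$ the usual power weights suffice. Take the kernel $\Omega(y-x)|y-x|^{-n}$, with $\Omega\ne0$ real, smooth, homogeneous of degree zero, of mean zero, and supported in $\Gamma_1$. For small $\eta>0$ let $\sigma=|x|^{\eta-n}$ and $w=\sigma^{1-p}$, so that $[w]_{A_p^+}\lesssim\eta^{1-p}$. The function $h=\sigma\one_{\{|x|<1\}}$ has $\|h\|_{L^p(w)}^p\simeq\eta^{-1}$, and $Th(x)\gtrsim\eta^{-1}|x|^{-n}$ for large $x$ in an open cone. Hence $\|T\|_{L^p(w)\to L^p(w)}\gtrsim\eta^{-1}\gtrsim[w]_{A_p^+}^{1/(p-1)}$. Duality and reflection give the exponent $1$.

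\mypara For $n\ge2$, Theorem~\ref{t:main} has no counterpart for the maximal function $M_+h(x)=\sup_{c_Q=x}\la|h|\ra_{Q^+}$. Take $\alpha=np-n+1$ in \eqref{e:example}, and $h=\one_{(0,1)^n}$. Then $M_+h(x)\gtrsim(1+|x'|)^{-n}$ for $-1<x_n<0$, so $M_+h\notin L^p(w)$. Thus a Coifman--Fefferman inequality with $M_+$ cannot give the theorem. One sided singular integrals behave better because their kernels decay near the horizontal directions.

\mypara Lerner \cite{L26} derives the theorem on the line from the inequality
\[
\int|Tf||g|\,dx\lesssim\int\sup_{c_Q=x}\la|f|\ra_{Q^+}\la|g|\ra_{Q^-}\,dx .
\]
This fails for $n\ge2$. Take a one sided homogeneous kernel whose angular part equals $(z_n/|z|)^{1/2}$ just above the equator. Let $g$ be the indicator of $(0,\eta)^n$, and $f$ its translate by $e_1+2\eta e_n$. The left side is $\simeq\eta^{2n+1/2}$. The supremum on the right vanishes unless $0<x_n<3\eta$, and is $\lesssim\eta^{2n}(1+|x|)^{-2n}$. So the right side is $O(\eta^{2n+1})$.

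\mypara Several questions remain. We do not know the least power of the logarithm that is needed in Corollary~\ref{c:cone}(1) when $m\ge2$. For operators with a jump, Theorem~\ref{t:jump} does not characterize the admissible weights. The endpoint $p=1$ is not treated here. We also expect the argument to apply to parabolic dilations, with the weights of \cite{KS} taken without time lag, but we have not written out that case.

\end{document}
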